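\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,enumitem}
\usepackage[colorlinks]{hyperref}

\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cO}{\mathcal O}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cR}{\mathcal R}
\newcommand{\cV}{\mathcal V}
\newcommand{\fY}{\mathfrak Y}
\newcommand{\ch}{\operatorname{ch}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\codim}{\operatorname{codim}}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{defn}[thm]{Definition}
\newtheorem{claim}[thm]{Claim}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\title[Higher orbifold Chern classes]{Higher orbifold Chern classes and a numerical characterization of quotient singularities}
\author{Claude}
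\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\cF$ be a reflexive sheaf on a normal compact complex variety. Suppose that, outside codimension $k$, it becomes free on local finite covers. We construct orbifold Chern classes of $\cF$ up to and including degree $k$, which are compatible with finite pullbacks, direct sums and duality. In particular, every reflexive sheaf on a klt variety has a third orbifold Chern class. On compact K\"ahler klt varieties, we prove an inequality in degree $k$ whose equality case characterizes quotient singularities. We also show that Mumford's intersection product has no local trilinear analogue on klt threefolds.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Intersection theory on normal varieties begins with Mumford's pairing of Weil divisors on a normal surface \cite{Mum61}. For quotient singularities, Chern classes were constructed in \cite{Mum83}, and the second of them is an ingredient of the abundance theorem for threefolds \cite{Kaw92}. Second Chern classes for arbitrary surface singularities were introduced by Wahl \cite{Wah93} and Langer \cite{Lan00}. Langer has recently completed the algebraic theory in degree two.

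\begin{thm}[\cite{Lan26}]\label{thm:langer}
A reflexive sheaf on a normal projective variety $X$ of dimension $n$ has a second Chern class, which is a multilinear form on $\mathrm{Pic}(X)^{n-2}$ compatible with finite pullbacks. On a surface, the resulting Chern character is additive on locally split exact sequences and multiplicative for Mumford's product.
\end{thm}

For compact complex varieties with quotient singularities in codimension 2, Ou \cite{Ou25} defined the classes of degree at most two by means of the orbifold modifications of \cite{KO25}, and he proved the Bogomolov-Gieseker inequality for them. See also \cite{FO25} and \cite{GP26}.

These theories stop in degree two. Ou's classes are pushforwards of the Chern classes of an orbifold vector bundle on a modification, and they are well defined because two such bundles differ only over a subset of codimension 3. In degree three the pushforward does depend on the choice. Langer's classes come from an asymptotic Riemann-Roch formula, and he shows in the appendix of \cite{Lan26} that in higher degrees this formula is incompatible with duality. To our knowledge, no third Chern class compatible with finite pullbacks was available, even on klt threefolds. We construct one in this paper.

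We say that a reflexive sheaf $\cF$ is a \emph{$\mathbb Q$-vector bundle} at $x$ if its reflexive pullback to some normal finite cover of a neighborhood of $x$ is locally free. The set $Z(\cF)$ of points where this fails is closed analytic, see Lemma \ref{lemma:frames}. If $X$ has quotient singularities in codimension 2, then $\codim Z(\cF)\ge 3$ for every $\cF$. This is the case when $X$ is klt, see \cite{GKKP11} and \cite{GK20}.

\begin{thm}\label{thm:classes}
Let $X$ be a normal compact complex variety of dimension $n$, let $2\le k\le n$, and let $\cF$ be a reflexive sheaf with $\codim Z(\cF)\ge k$. To every homogeneous polynomial $P$ of degree $j\le k$ in the Chern classes, one can attach a canonical class $\widehat P(\cF)\in H_{2n-2j}(X,\mathbb R)$, linear in $P$, with the following properties.
\begin{enumerate}
\item On any open set where $X$ is an orbifold and $\cF$ is an orbifold vector bundle, $\widehat P(\cF)$ restricts to the usual orbifold class.
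\item If $\pi\colon X'\to X$ is finite and surjective, with $X'$ a normal variety, then
\[\pi_*\widehat P(\pi^{[*]}\cF)=\deg\pi\cdot\widehat P(\cF).\]
\item If $0\to\cF'\to\cF\to\cF''\to0$ is locally split, then $\widehat\ch_j(\cF)=\widehat\ch_j(\cF')+\widehat\ch_j(\cF'')$.
\item If $\cV$ is a vector bundle, then $\widehat\ch_j(\cF\otimes\cV)=\sum_i\ch_i(\cV)\smallfrown\widehat\ch_{j-i}(\cF)$.
\item $\widehat P(\cF^*)=(-1)^j\widehat P(\cF)$.
\end{enumerate}
If $X$ has quotient singularities in codimension 2 and $j\le2$, these are the classes of \cite{Ou25}.
\end{thm}

Instead of choosing one orbifold vector bundle which extends $\cF$ on a modification, we consider all those which are nef over $X$. They form a directed set, along which the characteristic classes converge. We denote the limit by $P(\cF)^+$, and $\widehat P(\cF)$ is its symmetrization under duality. The limit also exists for polynomials in the Chern classes of several sheaves.

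In degree $k$, the class $(c_1(\cF)^k)^+$ depends on $\cF$ and not only on $\det\cF$. The next theorem shows that this dependence detects exactly the failure of $\cF$ to be a $\mathbb Q$-vector bundle.

\begin{thm}\label{thm:inequality}
Let $(X,\omega)$ be a compact K\"ahler klt variety of dimension $n$, let $2\le k\le n$, and let $\cF$ be a reflexive sheaf with $\codim Z(\cF)\ge k$. Then
\[\Big(\big(c_1(\cF)+c_1(\cF^*)\big)^k\Big)^+\cdot[\omega]^{n-k}\le0.\]
If $\det\cF$ is $\mathbb Q$-Cartier, then also
\[\big(c_1(\cF)^k\big)^+\cdot[\omega]^{n-k}\le c_1(\det\cF)^k\cdot[\omega]^{n-k}.\]
In either inequality, equality holds if and only if $\codim Z(\cF)>k$.
\end{thm}

\begin{cor}\label{cor:quotient}
Let $(X,\omega)$ be a compact K\"ahler klt variety of dimension $n\ge3$. Then
\[\Big(c_1(K_X)^3-\big(c_1(\Omega_X^{[1]})^3\big)^+\Big)\cdot[\omega]^{n-3}\ge0,\]
with equality if and only if $X$ has quotient singularities in codimension 3. The same holds with $k\le n$ in place of $3$, provided that $X$ has quotient singularities in codimension $k-1$.
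\end{cor}

Thus a single equality of Chern numbers decides whether a compact K\"ahler klt threefold is an orbifold. Theorem \ref{thm:classes} says nothing about multiplicativity, and our last result explains why.

\begin{thm}\label{thm:triple}
On klt threefolds, there is no trilinear intersection product of Weil divisors which is local and compatible with finite morphisms, in the sense of Definition \ref{defn:triple}.
\end{thm}

Our construction gives no classes of degree larger than $\codim Z(\cF)$, and we do not know whether they exist in general.

In rank one, our limit is the nef envelope of Boucksom-de Fernex-Favre \cite{BdFF12}, and the convergence argument is modeled on their local intersection theory. The closest predecessor of Theorem \ref{thm:inequality} is \cite[Theorem 5.11]{BdFFU15}, which says that numerically $\mathbb Q$-Cartier divisors on rational singularities are $\mathbb Q$-Cartier. An extremal description of the discriminant, by vector bundles on alterations, is in \cite{Lan26}. The idea of applying Kirwan's desingularization \cite{Kir85} to a frame bundle comes from Xu's construction of orbifold modifications, see \cite[Section 3]{LT19}.

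\section{Nef models of reflexive sheaves}

Throughout, $X$ is a normal compact complex variety of dimension $n$. An open subset is \emph{big} if its complement is analytic of codimension at least 2. Orbifolds are as in \cite[Section 2]{Ou25}, and they need not be standard. We treat them as smooth separated Deligne-Mumford stacks with trivial generic stabilizer, and we identify their divisors with $\mathbb Q$-Cartier divisors on the quotient space. Projective bundles parametrize quotients. We often use the negativity lemma: for a projective bimeromorphic morphism, an exceptional and relatively nef divisor is anti-effective.

An \emph{orbifold over $X$} is an orbifold $\fY$ with a morphism $q\colon\fY\to X$, such that the quotient space $Y$ is projective and bimeromorphic over $X$. Resolution of singularities is functorial, so it applies to Deligne-Mumford stacks. Any two orbifolds over $X$ are therefore dominated by a third, namely a resolution of the main component of their fiber product. Likewise, a coherent sheaf on $\fY$ becomes locally free modulo torsion on a higher orbifold, see \cite[Theorem 3.10]{DO23}. We pass to higher orbifolds without changing the notation.

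\begin{defn}
A model of a reflexive sheaf $\cF$ is a vector bundle $\cH$ on an orbifold $q\colon \fY\to X$, with a meromorphic isomorphism to $q^*\cF$ which is a holomorphic isomorphism over a big open subset of $X$. We identify a model with its pullbacks, and we order models by inclusion. The model is nef if $\cO_{\mathbb P(\cH)}(1)$ is nef on all fibers over $X$.
\end{defn}

Relative nefness is tested on curves. Hence it is preserved by pullbacks, direct sums, tensor products and locally free quotients.

\begin{lemma}\label{lemma:operations}
Let $\cH$ and $\cH'$ be nef models of $\cF$ and $\cF'$.
\begin{enumerate}
\item Let $\cG$ be a coherent sheaf on $X$ and let $u\colon\cG\otimes\cF\to\cF'$ be a morphism. Then, on a higher orbifold, $\cH'+u(q^*\cG\otimes\cH)$ is a nef model of $\cF'$. In particular, any two nef models of $\cF$ are contained in a third.
\item If $\cF'=\cF^*$, then $\cH\subseteq\cH'^*$. This also holds for models over an open subset of $X$.
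\end{enumerate}
\end{lemma}

\begin{proof}
On a higher orbifold the sum in (1) is locally free. Locally on $X$, the sheaf $\cG$ has finitely many generators, so the sum is a quotient of $\cH'\oplus\cH^{\oplus s}$ for some $s$. Hence it is nef.

In (2), the image of $\cH\otimes\cH'$ under the trace is, in the same way, a nef model of $\cO_X$. It has the form $\cO(D)$ with $D$ exceptional and relatively nef. The negativity lemma gives $D\le0$.
\end{proof}

We use frames to produce good nef models. Let $r$ be the rank of $\cF$, let $G=\mathrm{GL}_r(\mathbb C)$, and let $X^\circ$ be a big open subset on which $X$ is smooth and $\cF$ is locally free. For each irreducible representation $V_\lambda$ of $G$, the associated bundle on $X^\circ$ extends to a reflexive sheaf $\cF^{[\lambda]}$ on $X$, which is a direct summand of some $(\cF^{\otimes a}\otimes\cF^{*\otimes b})^{**}$. Set
\[\cR=\bigoplus_\lambda\cF^{[\lambda]}\otimes V_\lambda^*.\]
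This is the $\cO_X$-algebra of fiberwise algebraic functions on the frame bundle of $\cF|_{X^\circ}$, and $\cR^G=\cO_X$.

Let $\Lambda$ be a finite set of weights which contains those of the standard representation and of its dual. Let $\cR_\Lambda$ be the subalgebra generated by the corresponding summands, and let $T_\Lambda\to X$ be its analytic spectrum. It is reduced, and it contains the frame bundle over $X^\circ$ as a dense open subset. Over a small open set $U$, it is a closed $G$-stable subspace of $U\times V$ for some representation $V$.

Over a Stein compact set $K$ with $\cO(K)$ noetherian, $T_\Lambda$ comes from an affine $G$-scheme of finite type with ring of invariants $\cO(K)$. So invariant theory applies: each fiber over $X$ has a unique closed orbit, and closed $G$-stable subschemes have closed analytic images. In particular, the set
\[X_\Lambda=\{x\in X\mid\text{all points of $T_\Lambda$ over $x$ have finite stabilizers}\}\]
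is Zariski open. It increases with $\Lambda$.

\begin{lemma}\label{lemma:frames}
For $x\in X$, the following are equivalent.
\begin{enumerate}
\item $\cF$ is a $\mathbb Q$-vector bundle at $x$.
\item $x\in X_\Lambda$ for some $\Lambda$.
\item $\cF$ becomes free on a quasi-\'etale cover of a neighborhood of $x$.
\end{enumerate}
Moreover, $Z(\cF)=X\setminus X_\Lambda$ for all large $\Lambda$.
\end{lemma}

\begin{proof}
Assume (1). We may take a Galois cover of germs $(U',x')\to(X,x)$, with group $\Gamma$, on which $\cF$ becomes free. Then $\cR_x=(\cO_{U',x'}\otimes\mathbb C[G])^\Gamma$. This algebra is finitely generated over $\cO_{X,x}$, so it equals $\cR_{\Lambda,x}$ for large $\Lambda$. The fiber of $T_\Lambda$ over $x$ is then the image of $G$ under a finite equivariant map. This gives (2).

Assume (2), and let $t=(x,v)\in T_\Lambda\subseteq U\times V$. All orbits in the fiber over $x$ have the same dimension. They are therefore closed, and the fiber is a single orbit. Let $S\subseteq V$ be an affine subspace through $v$, complementary to the tangent space of the orbit, and put $U'=T_\Lambda\cap(U\times S)$. The map $G\times U'\to T_\Lambda$ is a local isomorphism at $(1,t)$. Hence, near $t$, the space $U'$ has pure dimension $n$ and is \'etale over $X^\circ$, and $t$ is isolated in its fiber over $x$. A component of the normalization of $U'$ is then a quasi-\'etale cover of a neighborhood of $x$. The tautological frame trivializes the pullback of $\cF$ over $X^\circ$, which gives (3).

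Clearly (3) implies (1). The last assertion holds because a decreasing family of analytic subsets of a compact space is stationary.
\end{proof}

\begin{prop}\label{prop:initial}
There are nef models $\cH_0$ of $\cF$ and $\cH_0'$ of $\cF^*$ such that $\cH_0'=\cH_0^*$ over $X\setminus Z(\cF)$.
\end{prop}

\begin{proof}
We use the following form of Kirwan's theorem, see \cite[Theorem 2.11]{ER21}. Consider a noetherian Artin stack with a separated and properly stable good moduli space. Then successive saturated blowups, along the canonical substacks of points with stabilizers of maximal dimension, lead to a separated tame stack. They induce blowups of the good moduli space, with centers outside the stable locus.

Choose $\Lambda$ with $X_\Lambda=X\setminus Z(\cF)$. We apply this theorem to $[T_\Lambda/G]$ over finitely many noetherian Stein compact sets whose interiors cover $X$. We index the steps by the dimension of the stabilizers, and we allow empty centers. The centers and the saturated blowups commute with flat base change on the good moduli space, so the local constructions glue.

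We obtain a separated Deligne-Mumford stack whose quotient space $X_1\to X$ is a composition of blowups with centers over $Z(\cF)$. The standard representation defines a vector bundle $\cV$ on this stack, which receives a morphism from the pullback of $\cF$. This morphism is an isomorphism over $X^\circ$.

There is an effective Cartier divisor $A$ on $X_1$, supported over $Z(\cF)$, such that $-A$ is ample over $X$. For large $m$, both $\cV(-mA)$ and $\cV^*(-mA)$ are nef over $X$. Their pullbacks to a resolution of the stack are the required models.
\end{proof}

\section{Higher orbifold Chern classes}

Let $Z\subseteq X$ be a closed analytic subset of codimension at least $k$, and denote its components of codimension $k$ by $Z_b$. Then $H_{2n-2k}(Z,\mathbb R)=\bigoplus_b\mathbb R[Z_b]$.

Let $\Psi\to X$ be a surjective projective morphism from a normal variety of dimension $n+d$. Let $D$ be a $\mathbb Q$-Cartier divisor on $\Psi$ supported over $Z$, and let $\eta_1,\dots,\eta_{d+k-1}$ be $\mathbb Q$-line bundles. We write the image of $\eta_1\cdots\eta_{d+k-1}\smallfrown[D]$ in $H_{2n-2k}(Z,\mathbb R)$ as
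\[\sum_b\,(D\cdot\eta_1\cdots\eta_{d+k-1})_b\,[Z_b].\]
The coefficient of $[Z_b]$ is the intersection number of the $\eta_i$ on the fiber of $D$ over a general point of $Z_b$. So it is nonnegative when $D$ is effective and the $\eta_i$ are nef over $X$. If $\eta_1$ is also a divisor supported over $Z$, then $D$ and $\eta_1$ can be exchanged.

\begin{lemma}\label{lemma:convergence}
Let $\cF_1,\dots,\cF_m$ be reflexive sheaves with $\codim Z(\cF_i)\ge k$. Let $P$ be a homogeneous polynomial of degree $j\le k$ in their Chern classes. Then the classes
\[q_*\big(P(\cH_1,\dots,\cH_m)\smallfrown[\fY]\big)\in H_{2n-2j}(X,\mathbb R)\]
converge along the directed set of tuples of nef models.
\end{lemma}

\begin{proof}
Let $Z=\bigcup Z(\cF_i)$, and let $\cH_{i,0}$ and $\cH'_{i,0}$ be as in Proposition \ref{prop:initial}. We may assume that the ideal of $Z$ becomes invertible on $\fY$. Let $E$ be a large multiple of its divisor. Then $-E$ is nef over $X$, and $\cH'^{*}_{i,0}\subseteq\cH_{i,0}(E)$. It is enough to consider nef models $\cH_i\supseteq\cH_{i,0}$. By Lemma \ref{lemma:operations}.(2), they satisfy
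\begin{equation}\label{eqn:sandwich}
\cH_{i,0}\subseteq\cH_i\subseteq\cH_{i,0}(E).
\end{equation}

Let $p\colon\Phi\to\fY$ be the fiber product of the complete flag bundles of the $\cH_i$, and let $d$ be its relative dimension. The determinants of the tautological quotients, including those of full rank, are nef over $X$. Their classes generate the polynomial ring of the Chern roots. Hence $P$ is a universal linear combination of classes $p_*(\xi_1\cdots\xi_N)$, where $N=d+j$ and each $\xi_a$ is such a determinant. We may assume that $P$ is one of these classes.

Take larger nef models $\widetilde\cH_i\supseteq\cH_i$. The two flag bundles agree over $X\setminus Z$. On a common modification, the inclusions of the models induce inclusions of the tautological quotients. Thus $\widetilde\xi_a=\xi_a+D_a$, with $D_a$ effective and supported over $Z$, and
\[\widetilde\xi_1\cdots\widetilde\xi_N-\xi_1\cdots\xi_N=\sum_aD_a\cdot\widetilde\xi_1\cdots\widetilde\xi_{a-1}\cdot\xi_{a+1}\cdots\xi_N.\]
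If $j<k$, the pushforward of the right side is zero, since $H_{2n-2j}(Z,\mathbb R)=0$. If $j=k$, it is a cycle $\sum m_b[Z_b]$ with $m_b\ge0$. By multilinearity, the numbers $m_b$ are additive in chains of models. So, when measured from the models $\cH_{i,0}$, they form nondecreasing nets. It remains to bound them.

Assume then that $\cH_i=\cH_{i,0}$, and let $r$ be the largest of the ranks. By \eqref{eqn:sandwich} we have $D_a\le rE$, so that
\[m_b\le r\sum_a(E\cdot\widetilde\xi_1\cdots\widetilde\xi_{a-1}\cdot\xi_{a+1}\cdots\xi_N)_b.\]
If $\eta$ is a product of $N-2$ relatively nef classes, then
\[(E\cdot\widetilde\xi_c\cdot\eta)_b-(E\cdot\xi_c\cdot\eta)_b=(D_c\cdot E\cdot\eta)_b\le0,\]
because $-E$ is relatively nef. Hence we can replace the $\widetilde\xi_c$ by the $\xi_c$ in the upper bound, one at a time. The resulting bound does not depend on the $\widetilde\cH_i$.
\end{proof}

\begin{defn}\label{defn:classes}
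We denote the limit in Lemma \ref{lemma:convergence} by $P(\cF_1,\dots,\cF_m)^+$. The orbifold class of $\cF$ attached to a polynomial $P$ of degree $j$ is
\[\widehat P(\cF)=\tfrac12\Big(P(\cF)^++(-1)^jP(\cF^*)^+\Big).\]
\end{defn}

\begin{proof}[Proof of Theorem \ref{thm:classes}]
Item (5) holds by definition. The other items are stable under duality, so it is enough to prove them for $P(\cF)^+$.

For (1), let $\cF_{\mathrm{orb}}$ be the orbifold vector bundle on the given open set. Both $\cF_{\mathrm{orb}}$ and its dual are nef models there. Lemma \ref{lemma:operations}.(2) gives $\cH_0\subseteq\cF_{\mathrm{orb}}$ and $\cH_0^*=\cH_0'\subseteq\cF_{\mathrm{orb}}^*$, so $\cH_0=\cF_{\mathrm{orb}}$. By \eqref{eqn:sandwich}, the same equality holds for every larger nef model. This proves (1). The comparison with \cite{Ou25} follows: for $j\le2$, a class in $H_{2n-2j}(X,\mathbb R)$ is determined by its restriction, in Borel-Moore homology, to the complement of an analytic subset of codimension 3.

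For (2), we may assume that $\pi$ is Galois with group $\Gamma$, since a Galois closure is Galois over both $X$ and $X'$. A nef model of $\cF$ pulls back to a nef model of $\pi^{[*]}\cF$, and this multiplies the pushforward of $P$ to $X$ by $\deg\pi$. We need to show that these pullbacks are cofinal.

Let $\cH'$ be a nef model of $\pi^{[*]}\cF$. The sum of its conjugates under $\Gamma$ is a nef model. By functoriality of the resolutions, it is a $\Gamma$-equivariant vector bundle on an orbifold $\fY'$ over $X'$ with a $\Gamma$-action. Now $[\fY'/\Gamma]$ is an orbifold over $X$, and the equivariant bundle descends to a nef model of $\cF$ on it. The pullback of this model contains $\cH'$.

For (3), start with any nef models $\widetilde\cH$, $\cH'$, $\cH''$ of $\cF$, $\cF'$, $\cF''$. By Lemma \ref{lemma:operations}.(1), we can enlarge $\cH''$ so that it contains the image of $\widetilde\cH$. We then enlarge $\cH'$ so that it contains the images of
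\[q^*\mathcal Hom(\cF,\cF')\otimes\widetilde\cH\quad\text{and}\quad q^*\mathcal Hom(\cF'',\cF')\otimes\cH''.\]
Each local splitting makes $\cH'\oplus\cH''$ a local model of $\cF$ which contains $\widetilde\cH$. Two splittings differ by a morphism $\cF''\to\cF'$, so they give the same local model. Hence these models glue to a nef model $\cH\supseteq\widetilde\cH$, with an exact sequence $0\to\cH'\to\cH\to\cH''\to0$. Such triples are thus cofinal, and (3) follows in the limit.

For (4), let $\widetilde\cH$ be a nef model of $\cF\otimes\cV$. By Lemma \ref{lemma:operations}.(1), the image of $q^*\cV^*\otimes\widetilde\cH$ under the contraction lies in a nef model $\cH$ of $\cF$. Then $\widetilde\cH\subseteq\cH\otimes q^*\cV$. So the models $\cH\otimes q^*\cV$ are cofinal, and (4) follows from the projection formula.
\end{proof}

\begin{remark}\label{rmk:classes}
We record two special cases.
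\begin{enumerate}
\item Every compact klt threefold has a Chern number $\hat c_3(T_X)$, which is multiplicative under quasi-\'etale covers. For an orbifold it is the orbifold Euler number.
\item Let $D$ be a Weil divisor on a compact klt threefold. Let $D_+$ and $D_-$ be its strict transforms on the small modifications where it becomes relatively ample and anti-ample. By the negativity lemma, $D_+$ and $-D_-$ are the largest nef models of $\cO_X(D)$ and $\cO_X(-D)$. Hence
\[6\,\widehat\ch_3(\cO_X(D))=\tfrac12\big(D_+^3+D_-^3\big).\]
\end{enumerate}
\end{remark}

\section{Numerical characterization of quotient singularities}

In this section, $X$ is klt, $\cF$ has rank $r$, and $Z=Z(\cF)$ has codimension at least $k$. For nef models $\cH\supseteq\cH_0$ of $\cF$ and $\cH'\supseteq\cH_0'$ of $\cF^*$, let $D=D(\cH,\cH')$ be the divisor of the determinant of the inclusion $\cH\subseteq\cH'^*$. It is effective and supported over $Z$, and it decreases when the models increase. We have
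\begin{equation}\label{eqn:D}
\det\cH\otimes\det\cH'=\cO(-D)\quad\text{and}\quad\cH'^*\subseteq\cH(D).
\end{equation}
In particular, $-D$ is nef over $X$.

For an effective and relatively anti-nef divisor $D$ over $Z$, put $e_b(D)=(D\cdot(-D)^{k-1})_b\ge0$. If two such divisors satisfy $D\ge D'$ over a general point of $Z_b$, then
\begin{equation}\label{eqn:monotone}
e_b(D)-e_b(D')=\sum_{i=0}^{k-1}\big((D-D')\cdot(-D)^i\cdot(-D')^{k-1-i}\big)_b\ge0.
\end{equation}
Let $e_b$ be the infimum of the numbers $e_b(D(\cH,\cH'))$. Then
\begin{equation}\label{eqn:defect}
\Big(\big(c_1(\cF)+c_1(\cF^*)\big)^k\Big)^+=-\sum_be_b[Z_b].
\end{equation}

\begin{prop}\label{prop:positive}
We have $e_b>0$ for every component $Z_b$ of $Z(\cF)$ of codimension $k$.
\end{prop}

Write $K_\fY+B=q^*K_X$. We say that $(X,cD)$ is klt at $x$ if $(\fY,B+cD)$ is sub-klt over a neighborhood of $x$.

\begin{proof}
Suppose that $e_b=0$. We reach a contradiction through three claims.

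\begin{claim}\label{claim:klt}
There is a point $x\in Z_b$ such that, for every $c>0$, some divisor $D=D(\cH,\cH')$ makes $(X,cD)$ klt at $x$.
\end{claim}

\begin{claim}\label{claim:fg}
If $(X,(r-1)D)$ is klt at $x$ for some $D=D(\cH,\cH')$, then $\cR_x=\cR_{\Lambda,x}$ for some $\Lambda$.
\end{claim}

\begin{claim}\label{claim:stabilizer}
Assume that $\cR_x=\cR_{\Lambda,x}$ and $x\notin X_\Lambda$. Then there is a constant $c>0$ such that $(X,cD)$ is not klt at $x$ for any $D=D(\cH,\cH')$.
\end{claim}

Together, the claims give a point $x\in Z_b$ which lies in some $X_\Lambda$. This contradicts Lemma \ref{lemma:frames}.
\end{proof}

We now prove the claims. The first one relies on a standard proof of Izumi's inequality \cite{Izu85}.

\begin{proof}[Proof of Claim \ref{claim:klt}]
Choose an increasing sequence of pairs of models whose divisors $D_i$ satisfy $e_b(D_i)\to0$. We first show that
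\begin{equation}\label{eqn:order}
\ord_\Gamma(D_i)\to0\quad\text{for every prime divisor $\Gamma$ over $X$ with center $Z_b$.}
\end{equation}

Let $Y_1\to X$ be a projective resolution which contains $\Gamma$, and on which the ideal of $Z_b$ defines a divisor $E_b$. Let $\Gamma_1,\dots,\Gamma_s$ be the components of $E_b$ which dominate $Z_b$. Fix a relatively ample line bundle $A$, and put $m_{aa'}=(\Gamma_a\cdot\Gamma_{a'}\cdot A^{k-2})_b$. For $a\ne a'$, this number is nonnegative, and it is positive if $\Gamma_a\cap\Gamma_{a'}$ dominates $Z_b$. The fibers of $Y_1\to X$ are connected, so the pairs with $m_{aa'}>0$ form a connected graph.

Regard $D=D_i$ as a $\mathbb Q$-divisor on a higher resolution $\nu\colon Y_2\to Y_1$, and let $d_a=\ord_{\Gamma_a}D$. The projection formula and the nefness of $-D$ give
\[\sum_{a'}m_{aa'}d_{a'}=(\nu^*\Gamma_a\cdot D\cdot\nu^*A^{k-2})_b\le0.\]
Hence $m_{aa'}d_{a'}\le|m_{aa}|d_a$ for $a\neq a'$. By connectedness, the $d_a$ are comparable to each other, with constants independent of $i$. The negativity lemma gives $D\ge\nu^*\nu_*D$. So there is $\delta>0$, independent of $i$, such that $D\ge\delta\ord_\Gamma(D)\,\nu^*E_b$ over a general point of $Z_b$. By \eqref{eqn:monotone},
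\[e_b(D_i)\ge\big(\delta\ord_\Gamma(D_i)\big)^k\,e_b(E_b).\]
The number $e_b(E_b)$ is the multiplicity of $X$ along $Z_b$, which is positive. This proves \eqref{eqn:order}.

Now fix a log resolution $\mu\colon Y_0\to X$, and write $K_{Y_0}+B_0=\mu^*K_X$. Choose $\beta\in(0,1)$ such that the coefficients of $B_0$ are at most $1-\beta$. Fix an integer $c>0$. The images in $Y_0$ of the non-klt loci of $(X,cD_i)$ form a decreasing sequence of analytic subsets of $\mu^{-1}(Z)$. It is eventually equal to some $W_c$.

Suppose that a component $W$ of $W_c$ dominates $Z_b$. Regard $D_i$ as a divisor on a projective resolution over $Y_0$, and let $N$ be an effective divisor there with $-N$ ample over $Y_0$. For rational $\varepsilon>0$, some multiple $m(D_i+\varepsilon N)$ is the divisor of an ideal sheaf $\mathfrak a$ on $Y_0$. The pair $(Y_0,B_0+\frac cm\mathfrak a)$ is not sub-klt at the general point of $W$.

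If we had $\frac cm\ord_W\mathfrak a<\beta$, then $(Y_0,\frac c{m\beta}\mathfrak a)$ would be klt at that point. Its convex combination with the log canonical pair $(Y_0,\mathrm{Supp}\,B_0)$, with weights $\beta$ and $1-\beta$, would be klt too, which is a contradiction. Letting $\varepsilon\to0$, we obtain $c\ord_W(D_i)\ge\beta$ for all $i$. This contradicts \eqref{eqn:order}.

Thus $\mu(W_c)$ does not contain $Z_b$. Any point $x\in Z_b\setminus\bigcup_c\mu(W_c)$ has the required property.
\end{proof}

For the second claim, we use the finite generation of adjoint rings. Let $W$ be a manifold which is projective over a Stein space. Let $L_1,\dots,L_s$ be line bundles, each $\mathbb Q$-linearly equivalent to a positive multiple of some $K_W+\Delta_i+A_i$, with $(W,\Delta_i)$ klt and $A_i$ relatively ample. Then the multigraded section algebra of the $L_i$ is locally finitely generated over the base. This is \cite[Corollary 1.1.9]{BCHM10}; see \cite{Fuj22} and \cite{DHP24} for the analytic version.

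\begin{proof}[Proof of Claim \ref{claim:fg}]
We replace $X$ by a small Stein neighborhood of $x$. Let $p\colon\Phi\to\fY$ be the complete flag bundle of $\cH$, with tautological quotients $\cQ_i$ of rank $i$. We use additive notation and omit pullbacks. By \eqref{eqn:D},
\[-K_{\Phi/\fY}=2\sum_{i<r}\det\cQ_i-(r-1)\det\cH=M+(r-1)D,\]
where $M=2\sum_{i<r}\det\cQ_i+(r-1)\det\cH'$. The line bundle $M$ is nef over $X$, and it is big over $X$ because it is $p$-ample. We have
\[K_\Phi+B+(r-1)D+M\sim_{\mathbb Q}0,\]
and $(\Phi,B+(r-1)D)$ is sub-klt because $p$ is smooth.

After shrinking the big open set $X^\circ$, the quotient space of $\Phi$ restricts over $X^\circ$ to the flag bundle $W^\circ$ of $\cF|_{X^\circ}$. Let $W$ be a log resolution of this quotient space which is an isomorphism on $W^\circ$, and such that $\Gamma=W\setminus W^\circ$ is a simple normal crossing divisor. By crepant pullback,
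\[K_W+\Delta+M\sim_{\mathbb Q}N,\]
where $\Delta$ and $N$ are effective and supported in $\Gamma$, and $(W,\Delta)$ is klt. As $M$ is relatively nef and big, we can write $\Delta+M\sim_{\mathbb Q}\Delta'+A$, with $(W,\Delta')$ klt and $A$ relatively ample.

We may also assume that $W$ dominates the flag bundle of a model of $\cF$ on a manifold. The determinants of the tautological quotients on $W^\circ$ then extend to line bundles $L_1,\dots,L_r$ on $W$. For $m$ large and divisible, the line bundles
\[mN,\qquad mN+\Gamma,\qquad mN\pm L_1,\ \dots,\ mN\pm L_r\]
are of the adjoint form described above. So their section algebra is finitely generated at $x$.

Restriction to $W^\circ$ maps this algebra to the algebra of sections of the line bundles $\sum a_iL_i|_{W^\circ}$, with $(a_i)\in\mathbb Z^r$. By the Borel-Weil theorem, the latter is the algebra $\bigoplus_\lambda\cF^{[\lambda]}$ of highest weight vectors of $\cR$. The map is surjective, since a section of $\cF^{[\lambda]}$ has a pole of finite order along $\Gamma$.

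Hence, for some $\Lambda$, the $G$-stable subalgebra $\cR_{\Lambda,x}$ contains all highest weight vectors of $\cR_x$. It is therefore equal to $\cR_x$.
\end{proof}

\begin{proof}[Proof of Claim \ref{claim:stabilizer}]
Let $t$ be a point of the closed orbit of $T_\Lambda$ over $x$. Its stabilizer has positive dimension, and it is reductive by Matsushima's theorem. So $t$ is fixed by a nontrivial one-parameter subgroup $\theta\colon\mathbb C^*\to G$.

Using a resolution of $T_\Lambda$, we choose a holomorphic map $\gamma\colon\mathbb D^n\to T_\Lambda$ from a polydisc, with $\gamma(0)=t$, such that the induced map $g\colon\mathbb D^n\to X$ has generic rank $n$. We compose it with
\[(z_1,\dots,z_n)\mapsto(z_1^\ell,z_1^\ell z_2,\dots,z_1^\ell z_n)\]
for large $\ell$, and keep the notation. In $U\times V$ we then have $\gamma-t=O(z_1^\ell)$. Since $\theta$ fixes $t$, the map $\gamma'=\gamma\cdot\theta(z_1)$ is also holomorphic, and it induces the same map $g$.

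Over $X^\circ$, the maps $\gamma$ and $\gamma'$ are two frames $(f_i)$ and $(f'_i)$ of $g^*\cF$, which differ by the matrix $\theta(z_1)$. Let $\ord$ be the order of vanishing along $\{z_1=0\}$. We will show that
\begin{equation}\label{eqn:gap}
\ord(g^*D)\ge1\quad\text{for every }D=D(\cH,\cH').
\end{equation}

Over a neighborhood of $x$, choose an effective divisor $A$ on $\fY$ with $-A$ relatively ample, and let $a$ be a local equation of $A$. Near a general point of $\{z_1=0\}$, after extracting a root $w$ of $z_1$, the map $g$ lifts to a chart of $\fY$. There the vectors $f_i^*$ of the dual frame are holomorphic sections of $g^*\cH^*$ outside $\{w=0\}$, and $a\circ g$ is a unit times a power of $w$.

For rational $\varepsilon>0$, the class $\cO_{\mathbb P(\cH)}(1)-\varepsilon A$ is ample over $X$. So its $m$-th multiple, for suitable $m$, is generated over a neighborhood of $x$ by finitely many sections $\sigma$. With respect to a Hermitian metric on the chart, this gives
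\[\max_\sigma|\sigma(\varphi)|\ge C^{-1}|a|^{m\varepsilon}\|\varphi\|^m\quad\text{for all }\varphi\in\cH^*.\]

Each $\sigma$ defines a section of the reflexive symmetric power of $\cF$. Hence $\sigma(f_i^*)$ is the value at $\gamma$ of an element of $\cR_x=\cR_{\Lambda,x}$, and it is locally bounded. It follows that $\|f_i^*\|=O(|a\circ g|^{-\varepsilon})$. For small $\varepsilon$ this is $O(|w|^{-1/2})$, so $f_i^*$ extends to a holomorphic section of $g^*\cH^*$.

The same argument, applied to $\cH'$ and $\gamma'$, shows that $f_j'$ extends to a holomorphic section of $g^*\cH'^*$. By \eqref{eqn:D}, the pairings $\langle f_i^*,f_j'\rangle$ have poles bounded by $g^*D$. These pairings are the entries of $\theta(z_1)$. Exchanging $\gamma$ and $\gamma'$, we get the same bound for $\theta(z_1)^{-1}$. One of these two matrices has a pole, which proves \eqref{eqn:gap}.

Let $\kappa$ be the coefficient of $\{z_1=0\}$ in the ramification divisor $K_{\mathbb D^n}-g^*K_X$. It does not depend on the models. Assume that $(X,cD)$ is klt at $x$, and lift $g$ to a log resolution near a general point of $\{z_1=0\}$. A logarithmic $n$-form pulls back to a form with at most a simple pole, so $\kappa-c\ord(g^*D)\ge-1$. By \eqref{eqn:gap}, we get $c\le\kappa+1$. Any larger $c$ proves the claim.
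\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:inequality}]
We have $[Z_b]\cdot[\omega]^{n-k}>0$. So the first inequality and its equality case follow from \eqref{eqn:defect} and Proposition \ref{prop:positive}.

Assume that $\det\cF$ is $\mathbb Q$-Cartier. By Proposition \ref{prop:initial} and the negativity lemma, $L=q^*\det\cF$ is a model of $\det\cF$ on a suitable orbifold. For a nef model $\cH\supseteq\cH_0$, write $\det\cH=L(-D_\cH)$. The divisor $D_\cH$ is relatively anti-nef. By the negativity lemma, it is effective and supported over $Z$. As $L$ is numerically trivial on the fibers,
\[c_1(\det\cF)^k\smallfrown[X]-\big(c_1(\cF)^k\big)^+=\sum_be_b'[Z_b],\quad\text{where }e_b'=\inf_\cH e_b(D_\cH).\]
Now $\cH'=(\bigwedge^{r-1}\cH\otimes L^{-1})+\cH_0'$ is a nef model of $\cF^*$, and $D(\cH,\cH')\le rD_\cH$. By \eqref{eqn:monotone}, we get $r^ke_b'\ge e_b>0$. This proves the second inequality and its equality case.
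\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:quotient}]
By Theorem \ref{thm:inequality}, it is enough to show that $x\notin Z(\Omega_X^{[1]})$ if and only if $X$ has at most a quotient singularity at $x$. One direction is clear.

Let $x\notin Z(\Omega_X^{[1]})$. By Lemma \ref{lemma:frames}, the germ $(X,x)$ has a quasi-\'etale cover $U'$ whose tangent sheaf is free. This cover is klt, so it is smooth by the Lipman-Zariski theorem for klt spaces, see \cite{GKKP11} and \cite{KS21}. The complement of an analytic subset of codimension 2 in a ball is simply connected. Hence the cover is Galois, and $(X,x)$ is a quotient singularity.
\end{proof}

\section{Triple intersections of Weil divisors}

On a normal surface, Mumford's number $D^2$ is the self-intersection of the strict transform on a resolution, plus a correction at each singular point. The correction is a quadratic form which depends only on the germ, and it behaves well under finite morphisms of germs. We now state what the analogous corrections must satisfy in dimension three. It suffices to consider small modifications.

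Let $X$ be a three-dimensional isolated klt germ, and let $Y_1$ and $Y_2$ be two small projective $\mathbb Q$-factorial modifications. For $D\in\mathrm{Cl}(X)_{\mathbb Q}$, the pullbacks of the strict transforms $D_{Y_1}$ and $D_{Y_2}$ to a common resolution differ by a compact divisor. So the number $D_{Y_2}^3-D_{Y_1}^3$ is well defined.

\begin{defn}\label{defn:triple}
A local triple product assigns to every such $Y\to X$ a cubic form $\varphi_Y\colon\mathrm{Cl}(X)_{\mathbb Q}\to\mathbb R$, which stands for the correction $D^3-D_Y^3$, subject to the following conditions.
\begin{enumerate}
\item $\varphi_{Y_1}(D)-\varphi_{Y_2}(D)=D_{Y_2}^3-D_{Y_1}^3$.
\item If a finite morphism of germs $\pi\colon X'\to X$ lifts to a morphism $Y'\to Y$, then $\varphi_{Y'}(\pi^*D)=\deg\pi\cdot\varphi_Y(D)$.
\end{enumerate}
\end{defn}

\begin{proof}[Proof of Theorem \ref{thm:triple}]
Suppose that a local triple product exists. Let $Q$ be the germ at $0$ of the space of $2\times2$ matrices of rank at most one. It has two small resolutions $Q^\pm\subseteq Q\times\mathbb P^1$, which record the column space and the row space. There is a class $\Pi\in\mathrm{Cl}(Q)$ whose strict transform on $Q^\pm$ is $\cO(\pm1)$. Transposition exchanges $Q^+$ and $Q^-$, and it sends $\Pi$ to $-\Pi$. By condition (2),
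\[\varphi_{Q^+}(\Pi)+\varphi_{Q^-}(\Pi)=0.\]

Let $X$ be the toric germ given by the cone over the pentagon with vertices
\[(1,0),\ (1,1),\ (0,1),\ (-1,0),\ (0,-1).\]
It is an isolated Gorenstein canonical singularity, and its toric divisor classes span a plane. The five triangulations of the pentagon by diagonals give five small projective $\mathbb Q$-factorial modifications $Y_\sigma$. Their nef cones $\sigma$ form a complete fan in this plane.

Let $D$ be a rational class in the interior of $\sigma\cap(-\tau)$, where $\sigma$ and $\tau$ are two of these cones. The exceptional fibers are curves. So, after replacing $D$ by a multiple, $D_{Y_\sigma}$ is generated by two sections $u_1,u_2$, and $-D_{Y_\tau}$ is generated by two sections $v_1,v_2$.

The matrix $(u_iv_j)$ vanishes only at the singular point of $X$. It therefore defines a finite morphism $\pi\colon X\to Q$. This morphism lifts to $Y_\sigma\to Q^+$ and to $Y_\tau\to Q^-$, and $\pi^*\Pi=D$. By condition (2),
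\begin{equation}\label{eqn:average}
\varphi_{Y_\sigma}(D)+\varphi_{Y_\tau}(D)=0.
\end{equation}
Both terms are polynomials in $D$. Hence $\varphi_{Y_\sigma}=-\varphi_{Y_\tau}$ on the whole plane, whenever $\sigma\cap(-\tau)$ has nonempty interior.

The fan has an odd number of rays. So there is a ray $\rho$ such that $-\rho$ lies in the interior of a cone $\sigma$. Let $Y_1$ and $Y_2$ correspond to the two cones adjacent to $\rho$. Then
\[\varphi_{Y_1}=-\varphi_{Y_\sigma}=\varphi_{Y_2}.\]

On the other hand, $Y_1$ and $Y_2$ differ by the exchange of one diagonal, which replaces a curve $C_1$ by a curve $C_2$. The common subdivision has one exceptional divisor $E$, and $E\to C_1\times C_2$ is finite and surjective. Take $D$ ample on $Y_1$, and let $D_1$ and $D_2$ be the pullbacks of its strict transforms. Then $D_{Y_1}\cdot C_1>0$ and $D_{Y_2}\cdot C_2<0$, and $D_2=D_1+aE$ with $a\ne0$. Since $E\cdot D_1^2=E\cdot D_2^2=0$, we get
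\[D_{Y_2}^3-D_{Y_1}^3=aE\cdot D_1\cdot D_2\ne0.\]
This contradicts condition (1).
\end{proof}

\begin{remark}
The proof of \eqref{eqn:average} uses only condition (2) and the homogeneity $\varphi_Y(mD)=m^3\varphi_Y(D)$ for $m\in\mathbb Z$. The equation says that $D^3$ must be the average of $D_{Y_\sigma}^3$ and $D_{Y_\tau}^3$. By Remark \ref{rmk:classes}.(2), this is the value given by Definition \ref{defn:classes}.
\end{remark}

\end{document}
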